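# Optimal trace reconstruction in the low deletion rate regime

Claude

*Autonomous unpublished manuscript*

## Abstract

A *trace* of an unknown string $x\in\{0,1\}^n$ is obtained by deleting each bit independently with probability $\delta$. Polynomially many traces are known to determine every $x$ when $\delta$ is polynomially small, but the degree of the polynomial has been unknown.

We determine it for all $\delta\le n^{-(1/7+\varepsilon)}$. Up to polylogarithmic factors, the number of traces necessary and sufficient is
$$1+\delta n+\delta^4n^{3/2},$$
and a polynomial-time algorithm attains this bound. The trace complexity is therefore sublinear throughout this range, and it has a phase transition at $\delta=n^{-1/6}$. Below the transition the hardest task is to measure a run. Above it the hardest task is to locate one defect in an alternating string.

## 1 Introduction

Write $\mathrm{Del}_\delta(x)$ for the law of a trace of $x$. In worst-case *trace reconstruction* [Lev01, BKKM04], an algorithm receives $n$, $\delta$ and independent samples from $\mathrm{Del}_\delta(x)$, and must output $x$. Let $T(n,\delta)$ be the least number of traces with which this can be done with probability $2/3$ for every $x\in\{0,1\}^n$.

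At constant $\delta$, a sequence of stretched-exponential upper bounds [HMPW08, DOS17, NP17, Cha21b] was recently improved to a quasipolynomial bound by Burudgunte, Valiant and Wang [BVW26]. Quasipolynomial running time followed in [OAI26a]. Holden and Lyons [HL20] and Chase [Cha21a] proved lower bounds of $\tilde\Omega(n^{5/4})$ and $\tilde\Omega(n^{3/2})$. It is now known that $T(n,\delta)$ is superpolynomial whenever $\delta^3\log n\to\infty$ [OAI26b].

**The low deletion rate regime.** Batu, Kannan, Khanna and McGregor [BKKM04] gave a polynomial-time algorithm for $\delta\le n^{-(1/2+\varepsilon)}$. They also observed that about $\delta n$ traces are needed to measure a long run. Chen, De, Lee, Servedio and Sinha [CDLSS21a] reached $\delta\le n^{-(1/3+\varepsilon)}$ with $O(n^{4/3})$ traces, and asked about higher rates.

The decoder of [OAI26a] is polynomial at every rate $n^{-c}$. For $0<c\le1$ it uses $n^{O(c^{-2}\log^6(2/c))}$ traces, with an unspecified constant in the exponent. Near-optimal bounds are known for special inputs, such as strings whose ones are well separated [ALN25]. For arbitrary strings, we know of no rate $n^{-c}$ with $0<c<1$ at which the upper and lower bounds matched.

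### 1.1 This work: the trace complexity at low deletion rates

Put $\Lambda=1+\delta n+\delta^4n^{3/2}$.

**Theorem 1 (Upper bound).** *Fix $\varepsilon>0$ and let $\delta\le n^{-(1/7+\varepsilon)}$. There is an algorithm* `Reconstruct` *that uses $\tilde O(\Lambda)$ traces, runs in time $n^{O_\varepsilon(1)}$, and recovers any $x\in\{0,1\}^n$ with probability at least $1-1/n$.*

**Theorem 2 (Lower bound).** *For every $\delta\le1/2$ we have $T(n,\delta)=\Omega(\Lambda)$, with an absolute implied constant.*

For fixed $c$, the two theorems give
$$T(n,n^{-c})=\begin{cases}\tilde\Theta(n^{1-c}),&1/6\le c\le1,\\ \tilde\Theta(n^{3/2-4c}),&1/7<c\le1/6.\end{cases}$$
At $\delta=n^{-1/3}$, just beyond the range of [CDLSS21a], the answer is $\tilde\Theta(n^{2/3})$. Within this range, the two classical examples of hard pairs are the hardest pairs of all, up to logarithmic factors.

## 2 Overview of our approach

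As in [CDLSS21a], we separate *deserts*, which are long subwords with a constant-length period, from the rest of the string. We alternate between aligning traces and measuring deserts. As in [HMPW08], we extend a known prefix one bit at a time.

Above rate $n^{-1/3}$, the end of a desert can no longer be recognized in a typical trace. Its position is uncertain by $L\approx\sqrt{\delta n}$. A window of that length contains $\delta L\gg1$ deletions, and each of them can look like the end of the desert.

### 2.1 Tracking and anchoring

Across a distance $L$, alignment drifts by only $w\approx\sqrt{\delta L}$. Our hypothesis on $\delta$ says that $\delta w\ll1$. This has two consequences.

- Between deserts, any two plausible explanations of a trace stay within $w$ of each other (Section 5).
- The channel can be inverted on $O(w)$ consecutive letters, using signed weights of bounded total size.

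We do not try to identify the end of a desert in a single trace. We sum a signed statistic over all possible locations, and the false ends cancel in expectation. A filter then suppresses the true irregularities that come later in the unknown part of $x$ (Section 6).

### 2.2 Measuring a desert

In a desert of period at least two, each isolated deletion leaves exactly one visible scar. Counting scars reduces the positional uncertainty from $\sqrt{\delta n}$ to $\sigma\approx\delta\sqrt n$.

Finding the center of a distribution of width $\sigma$ takes $\sigma^2$ samples. The $\delta\sigma$ false ends inside that width multiply the variance by $\delta\sigma$. The resulting cost is $\delta\sigma^3=\delta^4n^{3/2}$. A run of a single letter has no false ends, but it also has no scars to count, so it costs $\delta n$ (Section 7).

### 2.3 The overall algorithm

The filter depends on a short description of what follows the end of the desert. There are only polynomially many such descriptions. We enumerate them and compare them in pairs.

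### 2.4 Discussion

The running time of `Reconstruct` has a large exponent. At rates below $n^{-1/3}$ it uses fewer traces than the algorithm of [CDLSS21a], but more time.

The exponent $1/7$ is where our proof stops, and we do not claim that it is a second transition. In particular, we do not know whether the lower bound is tight at $\delta=n^{-1/8}$, where it becomes linear. Nor do we decide whether polynomially many traces suffice at any rate $n^{-o(1)}$.

## 3 Preliminaries

**Notation.** Strings are indexed from $0$. We write $X[t,t')$ and $X[t,t']$ for subwords and $X[t:]$ for a suffix. We append infinitely many zeros to $x$ and to every trace. Thus the source $X$ and the trace $z\sim\mathrm{Del}_\delta(X)$ are both infinite. Arithmetic with $\delta$ has unit cost.

Let $a(t)$ be the number of retained positions below $t$. Let $S_0=0$, and let $S_j$ be one more than the source position of $z_{j-1}$. Let $\mathcal F_j$ be generated by $S_j$ and the deletions below $S_j$. Given $\mathcal F_j$, the suffix $z[j:]$ has law $\mathrm{Del}_\delta(X[S_j:])$. The same holds at bounded stopping times.

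We use the Fine–Wilf theorem: a word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$.

**Parameters.** In Sections 3–7, assume that $\varepsilon<1/10$ and that $n$ is large. Implied constants may depend on $\varepsilon$. Set
$$k=\lceil40/\varepsilon\rceil,\qquad K=8k^2,\qquad m=4k+1,$$
$$L=\lceil(1+\sqrt{\delta n})\log^{10}n\rceil,\qquad r=\lceil(1+\sqrt{\delta L})\log^2n\rceil,\qquad w=10mr.$$
Then $w=\tilde O(\sqrt L)$, $w=o(L)$, and
$$\delta w=\tilde O(\delta+\delta^{7/4}n^{1/4})=o(n^{-\varepsilon}).$$
All source positions that matter lie in $[0,2n]$.

**Typical deletions.** "With high probability" (whp) means with failure probability $O(n^{-38})$. A quantity is *negligible* if it is $O(n^{-30})$. All our statistics are bounded by $n^2$, so such failures affect their first two moments negligibly. We use two facts.

- **(G1)** Whp, every interval $I$ contains $\delta|I|\pm(1+\sqrt{\delta|I|})\log^{3/2}n$ deletions, by Bernstein's inequality. The error term is always $o(L)$, and it is at most $r$ if $|I|\le L\log n$.
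- **(G2)** A fixed set of $O(w)$ positions contains more than $k$ deletions with probability at most $(O(\delta w))^{k+1}\le n^{-40}$. We apply this to $O(n)$ sets at a time, including all intervals of length $O(w)$.

**Kinks and deserts.** Throughout, $s$ is a primitive word (not a proper power) with $|s|\le k$. An *$s$-word* is a subword of $s^\infty$. Any $|s|$ consecutive letters of an $s$-word determine its continuation in both directions.

A position $t\ge2k-1$ of a word is an *$s$-kink* if the window of length $2k$ ending at $t$ is not an $s$-word. We say *kink* when $s$ is understood. An interval of length at least $2k$ whose windows are all $s$-words is itself an $s$-word. If a window is both an $s$-word and an $s'$-word, then $s'$ is a rotation of $s$, by Fine–Wilf.

A *desert* is a maximal interval of length at least $100L$ on which the string is an $s$-word for some $s$. Its *end* is the first position after it, which is an $s$-kink. Distinct deserts overlap in fewer than $2k$ positions. A word is *desert-free* if it has no desert.

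A kink of $z$ is *genuine* if its window comes from $2k$ consecutive source positions. It is then the image of a source kink. Other kinks of $z$ are *spurious*. One deletion creates at most $2k$ spurious kinks and destroys the windows of at most $2k$ source kinks.

**Exact reading.** The following is a local form of the generating-function inversion that underlies [DOS17, NP17]. Related extrapolations to deletion rate zero appear in [CDLSS21b]. For a tuple $g=(g_1,\dots,g_\ell)$ of positive integers, put
$$|g|=\sum_i g_i,\qquad\omega(g)=\prod_i\frac1{1-\delta}\Big(\frac{-\delta}{1-\delta}\Big)^{g_i-1},\qquad z_g=(z_{g_1-1},z_{g_1+g_2-1},\dots,z_{|g|-1}).$$

**Lemma 3.** *For bounded $\Phi$ and $z\sim\mathrm{Del}_\delta(V)$,*
$$\mathbf E\sum_g\omega(g)\,\Phi(z_g,z[|g|:])=\mathbf E\,\Phi(V[0,\ell),z'),\qquad z'\sim\mathrm{Del}_\delta(V[\ell:]).$$
*If $\ell=O(w)$, the total absolute weight is $O(1)$. The terms with $|g|>\ell$ have total absolute weight $O(\delta\ell)$, and those with $|g|>\ell+k$ have total absolute weight $O(n^{-40})$.*

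*Proof.* Successive trace letters advance the source by independent steps with generating function $G(t)=(1-\delta)t/(1-\delta t)$. The weight of one coordinate $g_i$ has generating function $H(t)=t/(1-\delta+\delta t)$. Since $H(G(t))=t$, the signed law of the source step between selected letters is the point mass at $1$. The steps are independent and the remaining trace is fresh, which proves the identity.

The terms with $|g|=\ell+e$ have total absolute weight at most $(1-\delta)^{-\ell}(2\delta\ell)^e$. This gives the remaining claims. ∎

To *read $\ell$ letters exactly* means to form this sum over $|g|\le\ell+k$. It takes polynomial time, and we will ignore the negligible truncation error.

**Zones.** For a set $P$ of offsets, define
$$Z(P)=\{i\in\mathbb Z:\ |i-(1-\delta)p|\le2r\text{ for some }p\in P\}.$$

**Lemma 4.** *Let $P\subseteq[0,100KL]$ have size $O(1)$. Whp, every translate of $Z(P)$ contains fewer than $K/2$ spurious kinks.*

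*Proof.* Suppose a translate contains a trace letter from source position $t$. By (G1), all windows ending in the translate come from the set $t+(P-P)+[-10r,10r]$. By (G2), for every $t$ this set contains at most $k$ deletions. They create at most $2k^2<K/2$ spurious kinks. ∎

## 4 The main algorithm

### 4.1 Hypotheses

Suppose a desert with word $s$ ends at $d$. Let $d=d_1<\dots<d_q$ be the first $K$ kinks in $[d,d+10L]$, or all of them if there are fewer. Put $d^*=d_K$ if $q=K$, and $d^*=d+10L$ otherwise.

The *profile* of this end is $\{d_l-d:l\le q\}$, and its *signature* is $X[d-2k+1,d^*]$. A letter at a position that is not a kink is determined by the preceding letters. Hence there are only $n^{O(K)}$ signatures, and they can be listed. The letters of a signature determine where it stops, so no signature is a proper prefix of another.

Given a prefix $u$ of length $i<n$, each infinite extension $X$ of $u$ has a *hypothesis*. This is the following prefix of $X$.

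- **Case 0:** $u$ is desert-free. The hypothesis is $X[0,i]$.
- **Case A:** $u$ has a desert, and its last desert ends at $d<i$. The hypothesis is $X[0,\max(i,d^*)]$.
- **Case B:** the last $100L$ letters of $u$ form an $s$-word. If the first kink $d\ge i$ satisfies $d\le i+3L$, the hypothesis is $X[0,d^*]$. Otherwise it is $X[0,i+3L]$, and we call it *far*.

The set $\mathcal H(u)$ of hypotheses can be listed in polynomial time.

A *test* for two hypotheses consists of a polynomial-time statistic $Y$ of one trace, a gap $\gamma>0$, and a labeling of the hypotheses as *low* and *high*. For some number $\mu$, it must satisfy:

1. $|\mathbf EY-\mu|\le\gamma/10$ for every source extending the low hypothesis.
2. $\mathbf EY\ge\mu+\gamma$ for every source extending the high hypothesis.
3. $\mathbf EY^2\le\gamma^2\,\tilde O(\Lambda)$ in both cases.

**Theorem 5.** *For any $h,h'\in\mathcal H(u)$ with $h_i\ne h'_i$, a test can be constructed in polynomial time.*

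### 4.2 The algorithm `Reconstruct`

Draw $\tilde O(\Lambda)$ traces once. Start with $u$ empty, and repeat the following steps $n$ times.

1. List $\mathcal H(u)$, and let $i=|u|$.
2. For each pair of hypotheses that differ at position $i$, construct the test of Theorem 5.
3. Estimate $\mathbf EY$ within $\gamma/10$ on the given traces. Do the same on simulated traces of the low hypothesis followed by zeros. Use the median of $O(\log n)$ means for both.
4. The high hypothesis wins if the first estimate exceeds the second by $\gamma/2$. Otherwise the low hypothesis wins.
5. Choose a hypothesis that wins all its comparisons, and append its bit at position $i$ to $u$. If there is none, stop.

### 4.3 Correctness of `Reconstruct`

Consider all comparisons in which $u$ is a prefix of $x$ and one participant is the true hypothesis. There are $n^{O(1)}$ of them, and they are determined by $x$ alone. By property 3, Chebyshev's inequality and a union bound, all their estimates are accurate with probability at least $1-1/n$.

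On that event, properties 1 and 2 show that the true hypothesis wins all its comparisons. Every hypothesis with the wrong bit therefore loses at least once. By induction the algorithm outputs $x$. This proves Theorem 1, given Theorem 5, which we prove in the next three sections.

## 5 Tracking between deserts

### 5.1 Two explanations cannot drift apart

**Lemma 6.** *Let $U$ be a known desert-free word of length at most $n$. There is a polynomial-time computable stopping time $\tau$ such that, for every source beginning with $U$, whp*
$$a(|U|)-w/2\le\tau\le a(|U|).$$

*Proof.* Consider the windows $W_i=[iw,(i+2)w)$ contained in $[0,|U|)$. Call $W_i$ *periodic* if $U$ has a period at most $w/2$ on it. Otherwise call it a *landmark*.

Consecutive periodic windows overlap in $w$ letters, so they have the same least period, by Fine–Wilf. A *plateau* is a maximal sequence of consecutive periodic windows. It is *fast* if its least period is at most $k$, and *slow* otherwise. A fast plateau spans fewer than $100L$ letters, since $U$ is desert-free.

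Call a set $A\subseteq[0,|U|)$ *plausible* if the following hold.

- **(T1)** Every interval of length $(m+1)w$ contains at most $k$ elements of $A$.
- **(T2)** The union of any $m$ landmarks that are consecutive in the list of landmarks contains at most $k$ elements of $A$.
- **(T3)** For each fast plateau $W_i,\dots,W_j$, the interval $[iw,(j+1)w)$ contains $\delta(j+1-i)w\pm r$ elements of $A$.

Let $\tau$ be the least $j$ such that $z[0,j)$ results from $U$ by deleting a plausible set. Put $\tau=|U|$ if there is none. Dynamic programming computes $\tau$ in time $n^{O(k)}$. Its state records the positions in $U$ and $z$, the last $k$ deletions, the last $k$ deletions in landmarks, and the count in the current plateau.

By (G1) and (G2), the true deletion set $A$ is plausible whp. Then $\tau\le a(|U|)$. Let $B$ be a plausible set witnessing $\tau$. We must show that $|B|-|A|\le w/2$. Put
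$$\Delta_i=|A\cap[0,iw)|-|B\cap[0,iw)|.$$

Call $W_i$ *clean* if it avoids $A\cup B$. Each deletion lies in at most two windows, and $m=4k+1$. Hence any $m$ consecutive windows include a clean one, and so do any $m$ consecutive landmarks.

The word on a clean window $W_i$ occurs in $z$ at two positions that are $|\Delta_i|$ apart. If $|\Delta_i|\le w/2$, it follows that:

- $\Delta_i=0$ when $W_i$ is a landmark;
- $\Delta_i$ is a multiple of the least period when $W_i$ is periodic.

We now follow $\Delta$ from left to right, starting at $\Delta_0=0$. By (T1), it changes by at most $k$ over any $m$ steps, and in particular across one landmark. By (T3), its net change across a fast plateau is at most $2r$.

In a slow plateau, successive clean windows are at most $m$ steps apart. Their values of $\Delta$ differ by at most $k$, and both are multiples of a period larger than $k$. So the values are equal, as long as they are at most $w/2$ in absolute value. The total change across a slow plateau is therefore at most $2k$.

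Starting from the beginning or from a clean landmark, we cross at most $m$ landmarks and $m$ plateaus before reaching the next clean landmark or the end of $U$. The accumulated change is at most $mk+2mr+k\le4mr<w/2$. This justifies each use of the bound $w/2$ above, and $\Delta$ returns to zero at the next clean landmark. Induction completes the proof. ∎

### 5.2 Reading the next bit

**Lemma 7.** *Let $u$ be a known desert-free word of length at most $n$. There are a bit $b$, a number $\mu$, and a polynomial-time statistic $F$ with $|F|=O(w)$ such that, up to negligible errors:*

- *$\mathbf EF=\mu$ for every source beginning with $ub$;*
- *$\mathbf EF\ge\mu+1$ for every source beginning with $u\bar b$.*

*Proof.* If $|u|<3w$, read $|u|+1$ letters exactly, output the last one, and take $b=0$.

Otherwise, apply Lemma 6 to $u$ with its last $2w$ letters removed. By (G2), whp
$$|u|-3w\le S_\tau\le|u|-2w.$$
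The probability of each value in this range depends only on $u$. From time $\tau$, read $3w+1$ letters $v$ exactly and output $T(v)$, defined as follows. Let $y$ be the last $2w$ letters of $u$.

Suppose $y$ has no period at most $w$. Let $T(v)$ be the letter after the first occurrence of $y$ in $v$, or $0$ if there is no such letter. The true occurrence has offset at most $w$, so an earlier occurrence would give $y$ a period at most $w$. Hence $T$ is the bit following $u$, and we take $b=0$.

Suppose instead that $y$ has a period $p\le w$. Let $T(v)$ be the least $\ell\in[2w,3w]$ with $v_\ell\ne v_{\ell-p}$, or $3w+1$ if there is none. Let $b$ be the bit that breaks this period after $u$. Then $T=|u|-S_\tau$ if the next bit is $b$, and $T\ge|u|-S_\tau+1$ otherwise.

In both cases Lemma 3 gives the conclusion. ∎

Since $w^2=\tilde O(\Lambda)$, this proves Theorem 5 in Case 0, with $\gamma=1/2$.

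## 6 Anchoring at the end of a desert

### 6.1 The anchor

Fix $s$, a position $d_0$, and a set $P\subseteq[0,10L]$ with $|P|\le2K$. Write $Z=Z(P)$. We say that $X$ *fits* these data if:

- $X[d_0-100L,d_0)$ is an $s$-word;
- its desert ends at some $d\in[d_0,d_0+3L]$;
- the profile of this end is contained in $P$.

For a trace index $j$ and $v\in\{0,1\}^{2k}$, call $(j,v)$ *admissible* if the following hold.

- **(A1)** The only kink of the word $z[j-2k,j)\,v$ is its last position.
- **(A2)** No kink $j'<j$ of $z$ has $j-j'\in Z$.
- **(A3)** No translate of $Z$ contains $K/2$ kinks of $z$ from $[j-20L,j)$.

Admissibility depends only on $v$ and the $21L$ trace letters before $j$.

Let $\mathcal J=\{j:|j-(1-\delta)d_0|\le4L\}$. Whp, $|S_j-d_0|\le5L$ for all $j\in\mathcal J$. Given a function $F(v,z')$ bounded by $M$, read $2k$ letters exactly from each $j\in\mathcal J$, and put
$$Y_j=\sum_{|g|\le3k}\omega(g)\,\mathbf 1[(j,v)\text{ admissible}]\,F(v,z[j+|g|:]),\qquad v=(z[j:])_g.$$
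Define $\bar F(V)=\mathbf EF(V[0,2k),z')$, where $z'\sim\mathrm{Del}_\delta(V[2k:])$. By Lemma 3,
$$\mathbf E[Y_j\mid\mathcal F_j]=\mathbf 1[(j,X[S_j,S_j+2k))\text{ admissible}]\ \bar F(X[S_j:]).\tag{1}$$
The right side vanishes unless $S_j+2k-1$ is a kink of the *source*. This is the cancellation of false ends.

For $l\le q$, put $t_l=d_l-2k+1$. Let $\mathcal A_l$ be the event that $t_l-1$ is retained and $(a(t_l),X[t_l,d_l])$ is admissible.

**Lemma 8.** *Suppose that $X$ fits.*

1. *Whp, the indicator in (1) is nonzero only at indices $j=a(t_l)$ with $l\le q$ for which $\mathcal A_l$ holds.*
2. *$\Pr[\mathcal A_1]=1-o(1)$. Up to a negligible error, this probability depends on $X$ only through $X[t_1,d]$.*
3. *$\Pr[\mathcal A_l]=O(\delta)$ for $2\le l\le q$.*
4. *Always $|Y_j|=O(M)$. Whp, among any $\ell$ consecutive indices of $\mathcal J$, all but $\tilde O(1+\delta\ell)$ have $|Y_j|=O(\delta M)$. If $|s|=1$, then whp only $O(1)$ of the $Y_j$ are nonzero.*

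*Proof.* (1) If $q<K$, then every source kink within reach of $\mathcal J$ is one of the $d_l$.

Suppose $q=K$ and $S_j>t_K$. At least $K-2k$ of the kinks $d_l$ lie below $S_j$. By (G2), at most $2k^2$ of their windows contain a deletion. By (G1), the images of the others lie in $a(d)+Z$ and in $[j-20L,j)$. Since $K-2k-2k^2\ge K/2$, condition (A3) fails. So whp every admissible index has $S_j\le t_K$.

(2) With probability $1-O(\delta r)$, there is no deletion in $(t_1-P)+[-10r,10r]$. Since $0\in P$, this gives (A1). All kinks in the $20L$ trace positions before $a(t_1)$ are spurious. Hence (A2) follows from (G1), and (A3) follows from Lemma 4.

Whp, the $21L$ letters before $a(t_1)$ come from the last $22L$ letters of the desert. These are determined by $X[t_1,d)$, which proves the second assertion.

(3) Except with probability $O(\delta)$, no position in $[d-2k,d]\cup[t_l-2k,t_l)$ is deleted. Put $j=a(t_l)$.

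If $t_l\le d$, the word in (A1) is $X[t_l-2k,d_l]$. It has a kink at $d<d_l$, so (A1) fails. If $t_l>d$, then $a(d)<j$ is a kink of $z$. By (G1),
$$j-a(d)=(1-\delta)(d_l-d)\pm(r+2k).$$
So $j-a(d)\in Z$, and (A2) fails.

(4) The terms with $|g|>2k$ contribute $O(\delta M)$. The remaining term vanishes unless $j+2k-1$ is a kink of $z$ and (A3) holds. By (G1), an interval of $\ell$ indices contains $\tilde O(1+\delta\ell)$ spurious kinks. By the proof of part 1, only $O(1)$ genuine kinks can contribute.

If $|s|=1$, then $Y_j\ne0$ requires a letter different from $s$ in $z[j,j+3k)$. Every such source letter is a kink. Again (A3) leaves only $O(1)$ possibilities. ∎

### 6.2 Strings that differ relative to the anchor

**Lemma 9.** *Theorem 5 holds in Case A. It also holds in Case B when neither hypothesis is far and their signatures differ.*

*Proof.* Take $d_0=d$ in Case A and $d_0=i$ in Case B. Let $P$ be the union of the two profiles. Every extension of either hypothesis then fits.

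Let $V$ and $V'$ be such extensions, each read from the start of its own signature. Their first difference is at an index $e$ determined by the hypotheses. In Case B this uses the fact that no signature is a proper prefix of another.

Put $Y=\sum_{j\in\mathcal J}Y_j$. By (1) and Lemma 8,
$$\mathbf EY=\Pr[\mathcal A_1]\,\bar F(X[t_1:])+O(\delta M),\qquad\mathbf EY^2=\tilde O\big((1+\delta L)^2M^2\big),$$
up to negligible errors.

If $e<2k$, take $F=\mathbf 1[v=V[0,2k)]$. The two expectations are $1-o(1)$ and $o(1)$.

If $e\ge2k$, the common word $V[2k,e)$ is desert-free. Let $F$ apply the statistic of Lemma 7 for this word to $z'$. The two sources have the same value of $\Pr[\mathcal A_1]$, up to a negligible error. Also $\delta M=O(\delta w)=o(1)$. So one expectation is within $o(1)$ of a value determined by the hypotheses, and the other exceeds that value by at least $1-o(1)$.

In both cases take $\gamma=1/2$. Finally,
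$$(1+\delta L)^2w^2=\tilde O\big((1+\delta L)^3\big)=\tilde O(1+\delta^{9/2}n^{3/2})=\tilde O(\Lambda).\qquad∎$$

## 7 Measuring a desert

Two possibilities remain in Case B: one hypothesis is far, or the signatures are equal. These tests determine the trace complexity.

### 7.1 Counting scars

For a word $y$, let $f(y)$ be $|y|$ plus the number of maximal intervals of $s$-kinks in $y$. Appending a letter increases $f$ by $1$ or $2$. Removing the first $\ell$ letters changes it by $O(\ell)$.

**Lemma 10.** *Let $|s|\ge2$. Let $U$ have length at most $n$ and have $\kappa$ kinks. For $y\sim\mathrm{Del}_\delta(U)$,*
$$\mathrm{Var}\,f(y)=O(\delta^2n+\delta\kappa+1).$$

*Proof.* Changing whether one position $t$ is deleted changes $f$ by $O(k)$. We claim that it does not change $f$ at all, unless $t$ is within $8k$ of an endpoint, a kink of $U$, or another deletion.

Near such a $t$, write the source as $(s_i)$, with indices extended periodically. After the deletion, the letters are $s_i$ for $i<t$ and $s_{i+1}$ for $i\ge t$. Let $\alpha<t\le\beta$ be the nearest indices on either side with $s_i\ne s_{i+1}$. They exist because $|s|\ge2$, and $\beta-\alpha\le k$.

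A window that misses $\alpha$ or $\beta$ agrees with one of the two periodic words, so it is an $s$-word. A window containing both has at least $k$ letters on one side of $t$. Their forced continuation fails at $\alpha$ or at $\beta$, so this window is not an $s$-word.

The deletion therefore creates exactly one new interval of kinks, and it shortens the word by one. This proves the claim. The Efron–Stein inequality now bounds the variance by $O(\delta(\delta n+\kappa+1))$. ∎

Put $\sigma_0=(\delta\sqrt n+\sqrt L+w)\log n$.

**Lemma 11.** *Suppose $X[0,d_0)$ is known, and its last $100L$ letters form an $s$-word with $|s|\ge2$. From the first $\lfloor(1-\delta)(d_0-40L)\rfloor$ letters of a trace, one can compute in polynomial time a number $\hat\jmath$ such that*
$$\Pr\big[|\hat\jmath-a(d_0)|\le\sigma_0/2\big]=1-o(1).$$

*Proof.* Let $E_l=[b_l,e_l)$, for $1\le l\le\lambda$, be the deserts of $X[0,d_0)$ in order, with words $s_l$. For $l<\lambda$, call $E_l$ *loud* if $[e_l,b_{l+1}+L)$ contains at least $K$ $s_l$-kinks. If $E_l$ is not loud, some window of $E_{l+1}$ is an $s_l$-word. Then $s_{l+1}$ is a rotation of $s_l$.

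Let $E_l$ be the last loud desert. If there is none, put $l=0$ and $e_0=-1$, and skip Step 1. If the procedure below runs out of letters, it returns an arbitrary value.

*Step 1: find $a(e_l)$.* In this step, kinks are $s_l$-kinks. The first $K$ kinks from $e_l$ onward have successive gaps at most $100L$, since a larger gap would create a desert between $E_l$ and $E_{l+1}$. Let $P\subseteq[0,100KL]$ be their offsets from $e_l$. Choose the first $j\ge(1-\delta)(e_l-L)$ such that $j$ is a kink of $z$ and $j+Z(P)$ contains at least $K/2$ kinks.

With probability $1-O(\delta r)$, there is no deletion in
$$Q=e_l+(P-P)+[-10r,10r].$$
Assume this, together with (G1), (G2) and the conclusion of Lemma 4. Then $a(e_l)$ qualifies.

An earlier qualifying $j$ would be a spurious kink. It cannot lie within $5r$ of $a(e_l)$, since that requires a deletion in $Q$. If it lies further left, then $j+Z(P)$ ends before the image of the $K$-th kink. By Lemma 4, this translate contains a genuine kink, which must be one of the first $K$. By (G1), the deletion responsible for the kink at $j$ then lies in $Q$, a contradiction. So $j=a(e_l)$.

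*Step 2: enter the next desert.* Put $t'=b_{l+1}+2L$. The word $X[e_l+1,t')$ is desert-free. Applying Lemma 6 from the trace index after $j$, or from index $0$ if $l=0$, gives an index $j'$ within $w/2$ of $a(t')$.

*Step 3: count scars.* Put $t''=d_0-50L$ and $U=X[t',t'')$. All deserts after $E_l$ have word $s$, up to rotation. Since none of them is loud, $U$ has $O(n/L)$ $s$-kinks.

Compute the mean $\bar f$ of $f$ on a trace of $U$. Dynamic programming on the last $2k+1$ retained letters does this in polynomial time. Let $j''$ be the least index with $f(z[j',j''))\ge\bar f$. The properties of $f$ give
$$|j''-a(t'')|\le\big|f(z[a(t'),a(t'')))-\bar f\big|+O(w).$$
Since $\delta n/L\le L$, Lemma 10 bounds the standard deviation here by $O(\delta\sqrt n+\sqrt L)$. Return $\hat\jmath=j''+50(1-\delta)L$. Chebyshev's inequality and (G1) complete the proof. ∎

### 7.2 The length test

**Lemma 12.** *Theorem 5 holds in Case B when one hypothesis is far or the two signatures are equal.*

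*Proof.* Put $d_0=i$. The hypotheses differ at $i$, so exactly one of them ends the desert at $d=d_0$. Label it high, and let $X$ extend it. Let $X'$ extend the other hypothesis. Let $P$ be the profile of $X$.

If $|s|\ge2$ and $\sigma_0<L/20$, put $\sigma=\sigma_0$. Take $\hat\jmath$ from Lemma 11 and clip it to $(1-\delta)d_0\pm L/10$. Otherwise put $\sigma=L/20$ and $\hat\jmath=(1-\delta)d_0$. In either case, $|a(t_1)-\hat\jmath|\le\sigma$ with probability $1-o(1)$ under $X$.

Use the anchor with $F\equiv1$, and define
$$\varphi(y)=\max\Big(0,\,1-\frac{|y+\sigma|}{10\sigma}\Big),\qquad Y=\sum_{j\in\mathcal J}\varphi(j-\hat\jmath)\,Y_j.$$
The number $\hat\jmath$ is determined before the first index of $\mathcal J$. Only indices within $L$ of $(1-\delta)d_0$ contribute.

*The gap.* Put $y_l=a(t_l)-\hat\jmath$. By (1) and Lemma 8,
$$\mathbf E_XY=\sum_{l\le q}\mathbf E[\mathbf 1_{\mathcal A_l}\varphi(y_l)]\tag{2}$$
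up to a negligible error. This is at least $0.8-o(1)$. If the other hypothesis is far, then whp $X'$ has no kink within reach of the contributing indices. So $\mathbf E_{X'}Y$ is negligible.

Suppose instead that the signatures are equal, and that the desert of $X'$ ends at $d_0+\Delta$. Then $X'$ fits, and $\Delta\ge1$ is a multiple of $|s|$. Through the end of its signature, $X'$ is obtained from $X$ by inserting $\Delta$ letters at position $d_0-30L$.

Couple the two deletion processes to agree outside the inserted block. Let $B\sim\mathrm{Bin}(\Delta,1-\delta)$ count the survivors in that block. It is independent of the deletions in $X$.

Whp, $\hat\jmath$ is computed before the block, and admissibility examines only letters after it. So the coupling preserves $\hat\jmath$ and the events $\mathcal A_l$, and it increases every $y_l$ by $B$. Therefore, up to a negligible error,
$$\mathbf E_XY-\mathbf E_{X'}Y=\sum_{l\le q}\mathbf E\big[\mathbf 1_{\mathcal A_l}(\varphi(y_l)-\varphi(y_l+B))\big].$$

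Put $\theta=\min(1,B/(10\sigma))$. Every difference $\varphi(y_l)-\varphi(y_l+B)$ has absolute value at most $\theta$. When $|y_1|\le\sigma$, the first difference is at least $0.8\,\theta$. The events $\mathcal A_l$ with $l\ge2$ have total probability $O(\delta)$. By the independence of $B$,
$$\mathbf E_XY-\mathbf E_{X'}Y\ge(0.8-o(1))\,\mathbf E\theta\ge\frac1{15\sigma}.$$
Formula (2), applied to $X'$, shows that $\mathbf E_{X'}Y$ is determined by the low hypothesis up to a negligible error. So $\gamma=1/(20\sigma)$ works in both cases.

*The second moment.* Write $\varphi_j=\varphi(j-\hat\jmath)$ and $I_j=\mathbf E[Y_j\mid\mathcal F_j]$. By Lemma 8, whp $\sum_j\varphi_jI_j=O(1)$.

Since $F\equiv1$, the variable $Y_j$ is $\mathcal F_{j+3k}$-measurable. So the terms $\varphi_j(Y_j-I_j)$ are martingale differences along each residue class modulo $3k$. Hence
$$\mathbf EY^2\le O(1)+O(1)\,\mathbf E\sum_j\varphi_j^2Y_j^2.$$
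By part 4 of Lemma 8, this is $\tilde O(1+\delta\sigma)$, and it is $O(1)$ when $|s|=1$. The same bounds hold for a far hypothesis, where only spurious kinks occur.

If $|s|=1$, then $\mathbf EY^2/\gamma^2=O(L^2)=\tilde O(1+\delta n)$. If $|s|\ge2$, then $\sigma\le\min(L,\sigma_0)$, and
$$\mathbf EY^2/\gamma^2=\tilde O(\sigma^2+\delta\sigma^3)=\tilde O(L^2+\delta^4n^{3/2}+\delta L^{3/2})=\tilde O(\Lambda).\qquad∎$$

Lemmas 7, 9 and 12 cover all cases. This proves Theorem 5, and with it Theorem 1.

## 8 The lower bound: Proof of Theorem 2

Write $H^2(P,Q)=\sum(\sqrt P-\sqrt Q)^2$. This quantity is subadditive on products and does not increase under processing. It is at most $\chi^2(P\|Q)$ and at least the squared total variation distance. Distinguishing two strings therefore takes $\Omega(1/H^2)$ traces, where $H^2$ is computed for one trace.

Padding both strings with a common suffix does not increase $H^2$. At least one trace is always needed, so we may assume that $n$ is large.

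### 8.1 Runs

This bound is due to [BKKM04]; we include the calculation. Take $0^\nu10^{\nu+1}$ and $0^{\nu+1}10^\nu$, with $\nu=\Theta(n)$. Reveal the outputs of the three runs separately.

The likelihood ratio of $\mathrm{Bin}(\nu,1-\delta)$ to $\mathrm{Bin}(\nu+1,1-\delta)$ at $j$ is $(\nu+1-j)/(\delta(\nu+1))$. Its variance under the second law is at most $1/(\delta(\nu+1))$. Thus $H^2=O(1/(\delta n))$, and $T(n,\delta)=\Omega(\delta n)$.

This proves Theorem 2 for $\delta\le n^{-1/6}$, where $\delta^4n^{3/2}\le\delta n$.

### 8.2 A defect in an alternating string

Now let $n^{-1/6}\le\delta\le1/2$. We use the pair from [Cha21a], a variant of the one in [HL20]:
$$x=(01)^\nu\cdot1\cdot01\cdot(01)^\nu,\qquad y=(01)^\nu\cdot01\cdot1\cdot(01)^\nu,\qquad\nu=\Theta(n).$$
The idea of revealing outputs block by block comes from [HL20], and it is also used in [OAI26b]. What we need here is the exact dependence on $\delta$.

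Each string consists of $2\nu$ outer blocks $01$, one middle block $01$, and one special block $1$. Reveal the ordered list of nonempty block outputs. Also reveal whether the middle and special blocks are empty, and the number $R$ of empty outer blocks. These data determine the trace.

The two flags and $R$ have the same law under $x$ and $y$. If the middle or the special block is empty, the two conditional laws of the list coincide. So condition on neither being empty. Since $R\sim\mathrm{Bin}(2\nu,\delta^2)$, we may also fix $R\in[\delta^2\nu,3\delta^2\nu]$, at a cost of $e^{-\Omega(\delta^2n)}$ in $H^2$.

Let $\pi$ be the law of the output of $01$, conditioned on being nonempty. It gives the output $1$ probability $\rho=\delta/(1+\delta)$. Let $h(u)$ be the probability that exactly $u$ of the left outer blocks are nonempty. Given $u$, the special block has rank $u+1$ in the list under $x$, and rank $u+2$ under $y$. All other entries are independent with law $\pi$.

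Let $\xi_j$ indicate that entry $j$ equals $1$. Relative to the product law $\pi^{\otimes(2\nu-R+2)}$, the two lists have densities
$$f_x=\frac1\rho\sum_uh(u)\,\xi_{u+1},\qquad f_y=\frac1\rho\sum_uh(u)\,\xi_{u+2}.$$
Under the product law the $\xi_j$ are independent, so
$$\mathbf E(f_x-f_y)^2=\frac{1-\rho}\rho\sum_u\big(h(u)-h(u-1)\big)^2.\tag{3}$$

The distribution $h$ is hypergeometric, with variance
$$v=\frac{R(2\nu-R)}{4(2\nu-1)}=\Omega(\delta^2n).$$
Every hypergeometric variable is distributed as a sum of independent Bernoulli variables [VM82]. Hence its characteristic function satisfies $|\hat h(\theta)|^2\le e^{-4v\sin^2(\theta/2)}$. Fourier inversion and Parseval's identity give
$$\max_uh(u)=O(v^{-1/2}),\qquad\sum_u\big(h(u)-h(u-1)\big)^2=O(v^{-3/2}).$$
So (3) is $O(\delta^{-4}n^{-3/2})$.

Finally, $f_x$ has mean $1$, and it is a sum of independent nonnegative terms of size $O(1/(\delta^2\sqrt n))$. A Chernoff bound gives
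$$\Pr[f_x<1/2]\le e^{-\Omega(\delta^2\sqrt n)}\le e^{-\Omega(n^{1/6})}.$$
Both densities are at most $1/\rho$. Therefore
$$\mathbf E\big(\sqrt{f_x}-\sqrt{f_y}\big)^2\le2\,\mathbf E(f_x-f_y)^2+\frac2\rho\Pr[f_x<1/2]=O(\delta^{-4}n^{-3/2}).$$
Averaging over the conditioning gives $H^2=O(\delta^{-4}n^{-3/2})$. Thus $T(n,\delta)=\Omega(\delta^4n^{3/2})$, which completes the proof of Theorem 2. ∎
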